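# Empty real surface germs and Lang's conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

S. Lang [L] conjectured that a function field of transcendence degree $n$ over $\mathbb R$ has the property $C_n$ whenever it is *nonreal*, i.e., whenever $-1$ is a sum of squares in it. Here $C_n$ means that every form of degree $d$ in more than $d^n$ variables has a nontrivial zero. Lang proved this for odd $d$, where the field need not be nonreal. Quadratic forms were treated by Witt for $n=1$ and by Benoist [Be] for $n=2$. The conjecture has recently been settled, by Wu [W] for $n=1$ and by Beraldo [B] in general.

The same question can be asked about germs. The field of real meromorphic functions on a normal real analytic surface germ is nonreal exactly when the germ is *empty*, i.e., its link has no real points. The simplest example is the cone $x^2+y^2+z^2=0$. Such a field has infinite transcendence degree, and the count of coefficients used in the global case does not apply to it. We prove that *these fields are $C_2$*.

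The earlier local results concern special forms. Choi, Dai, Lam, and Reznick [CDLR] obtained the bound $d^2$ for diagonal forms over $\mathbb C((x,y))$. Colliot-Thélène, Ojanguren, and Parimala [COP] obtained it for quadratic forms on henselian surface germs, both complex and empty real; see also [Hu]. We know of no published proof of the property $C_2$ for any of these fields.

Put $R=\mathbb R[[x,y]]$, and let $K=\mathbb R((x,y))$ be its field of fractions.

**1.1. Main Theorem.** *Let $F$ be a field of transcendence degree $n\ge0$ over $K$, and let $f_j$ be finitely many forms over $F$, of degrees $d_j\ge1$, in $N>\sum d_j^{\,n+2}$ variables. If $F$ is nonreal, or if all $d_j$ are odd, then the forms have a common nontrivial zero. In particular, a nonreal $F$ is a $C_{n+2}$ field.*

**1.2. Corollary.** *The same holds with $K$ replaced by the field of fractions of any two-dimensional excellent henselian local domain containing $\mathbb R$ and having residue field $\mathbb R$. In particular, the field of real meromorphic functions on an empty real surface germ is $C_2$.*

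The forms may have arbitrary singularities. As in [CDLR], we use Weierstrass division to pass from power series to polynomials. For general forms this gives only approximate zeros. On a smooth rationally connected variety an approximate point can be corrected by attaching rational curves (Section 5), so we have to find such a variety inside the given one.

The idea that sections over sufficiently many test varieties force a rationally connected subfamily is due to Graber, Harris, Mazur, and Starr [GHMS]. Over $\mathbb R$ it meets an obstacle: real solubility is not a Zariski closed condition, and a generic test surface does not represent all the others. We therefore allow the test surface to depend continuously on the unknown section. The resulting fixed point problems are solved by turning the second variation argument of [B] into an estimate of Morse indices.

## 2. Preliminaries

This section lists the known results on which the proof depends.

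### 2.1. Real closed fields

The letter $\Omega$ stands for a real closed extension of $\mathbb R$. We use freely Tarski's principle and the semialgebraic Tietze theorem, see [BCR].

Let $\Omega\subset\Omega'$. The elements of $\Omega'$ bounded by elements of $\Omega$ form a valuation ring. A maximal subfield of this ring containing $\Omega$ is real closed and maps onto the residue field. We always replace $\Omega$ by such a subfield. Then every bounded element of $\Omega'$ has a *limit* in $\Omega$, and so does every point of a projective space or a Grassmannian. Passing to the limit is a ring homomorphism, and it commutes with continuous semialgebraic maps defined over $\Omega$ on closed sets.

### 2.2. Rational curves

A *rationally connected* variety is assumed geometrically irreducible; a point is rationally connected. The maximal rationally connected quotient of a variety is defined over the ground field [K1, IV.5] and is not uniruled [GHS].

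A field is *large* if every smooth irreducible variety over it with a rational point has a dense set of rational points. A field with a nontrivial henselian valuation is large [P].

**2.2.1. Theorem** (Kollár [K2], [K3]). *Let $W$ be a smooth projective rationally connected variety of positive dimension over a large field of characteristic zero. For each rational point $w$ there is a morphism $f\colon\mathbb P^1\to W$ over this field with $f(0)=w$ and $f^*T_W$ ample.*

### 2.3. Approximate solutions

**2.3.1. Theorem** (Greenberg [G]). *If a finite system of forms over $\mathbb R[[x]]$ has a primitive zero modulo every power of $x$, then it has a nontrivial zero.*

**2.3.2. Lemma** (Elkik [E, 0.2 and Lemme 1]). *For a finite system $G$ of polynomials in $A[X]$, $X=(X_0,\dots,X_p)$, there is an ideal $\mathfrak h\subset A[X]$ with the following properties.*

1. *The scheme $\{G=0\}$ is smooth over $A$ exactly off the zero set of $\mathfrak h$.*
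2. *Let $A'$ be a noetherian $A$-algebra, complete with respect to a nonzerodivisor $\delta$. Let $w$ be a vector over $A'$ with $\delta^c\in\mathfrak h(w)A'$ and $G(w)\equiv0\bmod\delta^j$, where $j>2c$. Then $G(w')=0$ for some $w'\equiv w\bmod\delta^{j-c}$.*

The condition $\delta^c\in\mathfrak h(w)A'$ can be checked modulo $\delta^{c+1}$.

## 3. Models

### 3.1. Families and tests

Let $T=\mathbb A^r_{\mathbb R}$, $r\ge1$, with coordinates $u=(u_1,\dots,u_r)$. A *family* is a Zariski closed subset $\mathcal Y\subset T\times\mathbb P^p$ defined over $\mathbb R$.

A *surface of size $(a,b)$* is a vector $\gamma\in\Omega[x,y]^r$ with $\deg_x\gamma<a$ and $\deg_y\gamma<b$. Such surfaces form a vector space $M_{a,b}$ of dimension $rab$. A *pair* $\lambda=(\gamma,v)$ consists of a surface and a nonzero vector $v\in\Omega[x,y]^{p+1}$, taken up to a constant factor. Its *slope* is
$$\deg_xv/a+\deg_yv/b.$$
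The pairs of slope $\le c$ form the product of $M_{a,b}$ and a finite union of projective spaces.

A pair defines an $\Omega(x,y)$-point of $T\times\mathbb P^p$. The Zariski closure of this point over $\mathbb R$ is an irreducible family, the *locus* of the pair. If the locus is contained in $\mathcal Y$, we say that $\lambda$ *lies in* $\mathcal Y$, or that $v$ is a *lift* of $\gamma$ to $\mathcal Y$.

Let $L$ be a finite dimensional space of *forms on $\mathcal Y$*, i.e., of polynomials in $u$ and $v$, homogeneous of one degree in $v$, taken modulo the ideal of $\mathcal Y$. For $\lambda$ in $\mathcal Y$, denote by $L_\lambda\subset L\otimes\Omega$ the space of forms vanishing on $\lambda$. A *class* is a finite union of collections of pairs of the form
$$\mathcal C(\mathcal Y,L,j)=\{\lambda\text{ in }\mathcal Y\mid\dim L_\lambda\ge j\}.$$
Taking $j=0$, we regard each family as a class.

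A *test* is a bounded continuous semialgebraic map $g$, defined over some $\Omega$, from the pairs of size $(a,b)$ and slope $\le c$ to $M_{a,b}$. When necessary, we extend it to greater slopes. A *solution* of $g$ is a pair, over any real closed extension of $\Omega$, such that
$$g(\gamma,v)=\gamma.$$

The test *excludes* a class $\mathcal C$ *up to slope $c$* if it has no solution of slope $\le c$ in $\mathcal C$. A class is *negligible* if, for every $c$, some test excludes it up to slope $c$. By Tarski's principle this test can then be chosen over $\mathbb R$. A family is *soluble* if it is not negligible. Thus $\mathcal Y$ is soluble if there is a constant $c$ such that every test, of any size, has a solution of slope $\le c$ in $\mathcal Y$.

### 3.2. The model of a system of forms

Let $F$ and $f_j$ be as in 1.1, and let $t=(t_1,\dots,t_n)$ be a transcendence basis of $F/K$. Since $R$ contains a transcendence basis of $K/\mathbb R$, there are algebraically independent $u_1,\dots,u_r\in R$ and a finite extension $F_0\subset F$ of $\mathbb R(u,t)$ containing the coefficients of the $f_j$. If $F$ is nonreal, we choose $F_0$ nonreal.

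Pick a basis $e_1=1,e_2,\dots,e_\rho$ of $F_0$ over $\mathbb R(u,t)$ such that $B=\bigoplus\mathbb R[u,t]e_i$ is a ring. Clearing denominators, we assume that the $f_j$ have coefficients in $B$. In the nonreal case we also fix a relation
$$q_0^2+\dots+q_l^2=0,\qquad q_\nu\in B,\quad 0\ne q_0\in\mathbb R[u,t].$$
Otherwise we put $l=0$.

Let $\theta$ exceed the degrees in $(u,t)$ of all these data, including the structure constants of $B$. Fix $m>2\theta$ so large that
$$N(m-2\theta)^{n+2}-\sum_j(d_jm+d_j\theta+\theta)^{n+2}>(l+1)(r+1).\tag{$*$}$$
Substitute into the $f_j$ the expression
$$X=\sum X_{\alpha,i}\,t^\alpha e_i,\qquad 0\le\alpha_1,\dots,\alpha_n<m,$$
where each $X_{\alpha,i}$ is a vector of $N$ unknowns. Equating to zero the coefficients of all $t^\beta e_i$, we obtain a family $\mathcal X\subset T\times\mathbb P^p$ with $p+1=N\rho m^n$. We call it the *model* of the system.

**3.2.1. Proposition.** *The model $\mathcal X$ is soluble.*

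*Proof.* Fix a real test $g$ of size $(a,b)$. Put $M=M_{a,b}(\mathbb R)$, and let $Q\subset M$ be a cube containing the values of $g$ in its interior.

For $\gamma\in M$, let $B_\gamma$ be the free $\mathbb R[x,y,t]$-module, with its ring structure, obtained from $B$ by the substitution $u=\gamma$. Let $B_\gamma(\ell)$ be spanned by the elements $x^iy^jt^\alpha e_k$ with $i<\ell a$, $j<\ell b$, and all $\alpha_\nu<\ell$. Its dimension is $\rho ab\ell^{n+2}$, and
$$B_\gamma(\ell)B_\gamma(\ell')\subset B_\gamma(\ell+\ell'+\theta).$$
The vector space $V=B_\gamma(m)^N$ does not depend on $\gamma$, and its elements have slope $<2m$. The form $f_j$ maps it to $B_\gamma(d_jm+d_j\theta+\theta)$. We need $\gamma\in Q$ and $X\in V\smallsetminus0$ with $g(\gamma,X)=\gamma$ and all $f_j(X)=0$.

Suppose first that all $d_j$ are odd. Then $(\gamma-g,(f_j))$ is a section of the bundle $M\oplus\xi^{\oplus k}$ over $Q\times\mathbb P(V)$, where $\xi$ is the tautological line bundle and $k<\dim V$ by $(*)$. Its Euler class modulo 2, relative to the boundary, is the product of the fundamental class of $(Q,\partial Q)$ and $w_1(\xi)^k$. This class is nonzero, so the section has a zero.

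Now let $F$ be nonreal. Choose Euclidean norms, and consider the function
$$E_\gamma(X)=\sum\|f_j(X)\|^2$$
on the unit sphere $S\subset V$. Call $\gamma$ *good* if $q_0(\gamma,t)\ne0$. Good surfaces are dense in $M$. We claim that, for good $\gamma$, every critical point $X$ with $E_\gamma(X)>0$ has index $>\dim M$.

The computation follows [B, Lemma 2]. At $X$ we have $dE_\gamma=\mu\langle X,\cdot\rangle$, and $\mu>0$ by Euler's identity. The Hessian on $X^\perp$ is
$$w\mapsto d^2E_\gamma(w,w)-\mu\|w\|^2.$$
If the claim fails, this form is nonnegative on a subspace $V'\subset X^\perp$ of codimension $\le\dim M+1$ in $V$. By $(*)$, there is a nonzero $w\in B_\gamma(m-2\theta)^N$ such that $df_j(X)w=0$ for all $j$ and $w_\nu=q_\nu w\in V'$ for all $\nu$. Then $w_0\ne0$, $df_j(X)w_\nu=0$, and
$$\sum_\nu d^2f_j(X)(w_\nu,w_\nu)=\Bigl(\sum_\nu q_\nu^2\Bigr)d^2f_j(X)(w,w)=0.$$
Hence the values of the Hessian at the $w_\nu$ add up to $-\mu\sum\|w_\nu\|^2<0$. This contradiction proves the claim.

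Let $\eta>0$ be a regular value. The bound on the indices survives a small Morse perturbation of $E_\gamma$ on $\{E_\gamma\ge\eta\}$, see [M, §22]. So $S$ is obtained from $\{E_\gamma\le\eta\}$ by attaching cells of dimension $>\dim M$. Since $\dim S>\dim M$, it follows that $\{E_\gamma<\eta\}$ is nonempty and $(\dim M-1)$-connected, for every good $\gamma$ and every $\eta>0$.

Triangulate $Q$ so finely that each simplex $\Delta$ has a good surface $\gamma_\Delta$ with $|E_\gamma-E_{\gamma_\Delta}|<\eta$ on $S$ for all $\gamma\in\Delta$. We construct a continuous map $\sigma\colon Q\to S$ by induction on skeleta, with $E_\gamma(\sigma(\gamma))<(2i+2)\eta$ on the $i$-skeleton. The boundary of an $i$-simplex $\Delta$ is already mapped to $\{E_{\gamma_\Delta}<(2i+1)\eta\}$, and we extend $\sigma$ over $\Delta$ within this set.

By Brouwer's theorem, $g(\gamma,\sigma(\gamma))=\gamma$ for some $\gamma\in Q$. It remains to let $\eta\to0$ and use the compactness of $Q\times S$. ∎

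### 3.3. Composite tests

Let $\varepsilon\in\Omega'$ be positive and infinitesimal over $\Omega$. Let $(\Gamma,v)$ be a pair of size $(sa,s'b)$ over $\Omega'$. Its *blocks* are the $ss'$ pairs of size $(a,b)$ given by
$$\gamma_{ij}=\Gamma(i+\varepsilon x,j+\varepsilon y)\bmod(x^a,y^b),\qquad v_{ij}=v(i+\varepsilon x,j+\varepsilon y),$$
where $1\le i\le s$ and $1\le j\le s'$. By the Chinese remainder theorem, $\Gamma\mapsto(\gamma_{ij})$ is a linear isomorphism.

**3.3.1. Lemma.** *Suppose that all $\gamma_{ij}$ are bounded over $\Omega$, and let $\lambda_{ij}$ be the limits of the blocks.*

1. *If a form $h$ with bounded coefficients vanishes on $(\Gamma,v)$, then $\lim h$ vanishes on each $\lambda_{ij}$. In particular, a class containing $(\Gamma,v)$ contains all $\lambda_{ij}$.*
2. *The mean of the slopes of the $\lambda_{ij}$ does not exceed the slope of $(\Gamma,v)$.*

*Proof.* In one variable, a polynomial $\Gamma$ with bounded blocks $\gamma_i$ has coefficients $O(\varepsilon^{1-a})$. Hence $\Gamma(i+\varepsilon x)-\gamma_i=O(\varepsilon)$. Taking the tensor product of the operators for $x$ and $y$, we obtain
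$$\lim\Gamma(i+\varepsilon x,j+\varepsilon y)=\lim\gamma_{ij}.$$
This gives (1).

Put $\bar v_{ij}=\lim v_{ij}$ and fix $j$. Choose a linear functional $\ell$ and $y_0\in\Omega$ such that each $\ell(\bar v_{ij}(x,y_0))$ is nonzero of degree $\deg_x\bar v_{ij}$. Then $\ell(v(x,j+\varepsilon y_0))$ has at least $\deg_x\bar v_{ij}$ roots at a distance $O(\varepsilon)$ from $i$. Therefore
$$\sum_i\deg_x\bar v_{ij}\le\deg_xv.$$
Together with the symmetric inequality, this gives (2). ∎

Given tests $g_{ij}$ of size $(a,b)$ over $\Omega$, their *composite* is the test over $\Omega'$ whose value at $(\Gamma,v)$ has blocks $g_{ij}(\gamma_{ij},v_{ij})$. If $(\Gamma,v)$ is a solution of the composite, then $\lambda_{ij}$ is a solution of $g_{ij}$. A composite of copies of one test is called its *multiple*.

**3.3.2. Lemma.** *If a test excludes a class up to slope $c$, then so do its multiples. A finite union of negligible classes is negligible.*

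*Proof.* The first statement holds because some limit block has slope $\le c$. For two classes, take tests excluding them up to slope $2c$, pass to multiples of the same size, and compose these with $(s,s')=(2,1)$. ∎

Every soluble family contains a *minimal* one, i.e., a soluble family whose proper subfamilies are all negligible. A minimal family is irreducible by 3.3.2. Constant tests show that it dominates $T$.

**3.3.3. Proposition.** *Let $\mathcal Y$ be a minimal soluble family and $L$ a finite dimensional space of forms on $\mathcal Y$. Then the class $\mathcal C(\mathcal Y,L,1)$ is negligible.*

The proof is a colouring argument of the Lusternik–Schnirelmann type; cf. the universal mappings of [Ho].

*Proof.* We show that $\mathcal C_j=\mathcal C(\mathcal Y,L,j)$ is negligible by descending induction on $j\ge1$. For $j>\dim L$ it is empty.

Let $H$ be the Grassmannian of $j$-dimensional subspaces of $L$. For $h\in H$, denote by $\mathcal Y_h\subsetneq\mathcal Y$ its zero set. Fix $c$, and put $q=\dim H+1$ and $c'=(q+1)c$.

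By minimality, for each $h\in H(\mathbb R)$ some real test excludes $\mathcal Y_h$ up to slope $c'$. Its real solutions of slope $\le c'$ form a compact set, so it also excludes $\mathcal Y_{h'}$ for all $h'$ near $h$.

Cover $H$ by closed semialgebraic sets $H_1,\dots,H_q$, each a finite disjoint union of small closed pieces. For example, take a fine triangulation. In its second barycentric subdivision, take the closed stars of the barycenters of the original simplices, grouped by dimension. If the pieces are small enough, one test serves for all $h$ in a given piece. Since the piece is closed, the multiples of this test serve as well, by 3.3.1.

Thus we obtain tests of one size over some $\Omega$: a test $g_0$ and, for $1\le i\le q$, a bounded continuous semialgebraic family of tests $g_i^h$, $h\in H$. They have the following properties up to slope $c'$:

- $g_0$ excludes $\mathcal C_{j+1}$;
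- $g_i^h$ excludes $\mathcal Y_h$ whenever $h\in H_i$.

Let $Q$ be a cube over $\Omega$ containing the values of all these tests. Consider pairs $\lambda$ over $\Omega'$ with $q+1$ blocks $\lambda_0,\dots,\lambda_q$ in one row. Let $A$ be the set of $\lambda\in\mathcal C_j$ of slope $\le c$ such that the surfaces of all blocks lie in $Q$ and $\lambda_0$ is a solution of $g_0$.

The set $A$ is closed, bounded, and semialgebraic. By 3.3.1 it is disjoint from $\mathcal C_{j+1}$. Hence $\lambda\mapsto L_\lambda$ is a continuous map $A\to H$.

Define a test $g$ through its blocks. The block number $0$ of $g(\lambda)$ is $g_0(\lambda_0)$. For $i\ge1$, the block number $i$ is $g_i^{L_\lambda}(\lambda_i)$ on $A$, extended to the other pairs with values in $Q$.

Suppose that $g$ has a solution $\lambda\in\mathcal C_j$ of slope $\le c$. Then $\lambda\in A$. Put $h=\lim L_\lambda$ and choose $i$ with $h\in H_i$. The pair $\lim\lambda_i$ is a solution of $g_i^h$, has slope $\le c'$, and lies in $\mathcal Y_h$. This is a contradiction. ∎

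## 4. Existence of rationally connected models

### 4.1. Generic pairs

The *defect* of a vector of polynomials of given size over a field $k$ is the number of its coefficients minus their transcendence degree over $k$.

**4.1.1. Proposition.** *Let $\mathcal Y$ be a minimal soluble family and $\eta>0$. There is a constant $C$ with the following property. For every negligible class $\mathcal C$ and every $D_0$, there is a pair $(\gamma,v)\notin\mathcal C$ of size $(D,D)$, $D\ge D_0$, whose slope is $\le C$, whose locus is $\mathcal Y$, and whose surface has defect $\le\eta D^2$ over $\mathbb R$.*

*Proof.* Let $c$ be a constant of solubility of $\mathcal Y$. Choose $s\ge2$ with $2r/s^2\le\eta$, and put
$$e=\dim\mathcal Y+1,\qquad c_j=s^{2(e-j)}c,\qquad C=c_0.$$
Suppose that the statement fails for some $\mathcal C$ and $D_0$. For $0\le j\le e$ we construct a test $g_j$ and a family $\mathcal Y_j\subsetneq\mathcal Y$ with this property:

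> every solution of $g_j$ in $\mathcal Y$ of slope $\le c_j$ has a locus of dimension $\ge j$ contained in $\mathcal Y_j$.

For $j=e$ this is absurd, since such a solution exists. We start with $\mathcal Y_{-1}=\varnothing$ and any test $g_{-1}$.

By 3.3.2, some test $g'$ excludes $\mathcal C\cup\mathcal Y_{j-1}$ up to slope $s^2c_j$. Let $g_j$ be the composite of $s\times s$ tests of a large size $(D',D')$. One of them is a multiple of $g_{j-1}$ and one is a multiple of $g'$. The others are constant, and all coefficients of their values are algebraically independent over $\mathbb R$.

Let $\lambda$ be a solution of $g_j$ in $\mathcal Y$ of slope $\le c_j$. By 3.3.1, it lies neither in $\mathcal C$ nor in $\mathcal Y_{j-1}$. If $j>0$, its locus contains the locus of a solution of $g_{j-1}$ of slope $\le c_{j-1}$. The latter locus lies in $\mathcal Y_{j-1}$, so the inclusion is strict. Hence the locus of $\lambda$ has dimension $\ge j$.

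Because of the constant blocks, the surface of $\lambda$ has defect $\le2rD'^2\le\eta(sD')^2$. By our assumption, the locus of $\lambda$ is therefore not $\mathcal Y$.

Finally, all these solutions lie in one proper subfamily $\mathcal Y_j$. Otherwise, for each finite set of nonzero forms on $\mathcal Y$ there would be a solution on which their product does not vanish. An ultraproduct of such solutions would be a solution with locus $\mathcal Y$. ∎

### 4.2. Rigidity

In this subsection all coefficients lie in a sufficiently large algebraically closed field $\mathbb U\supset\mathbb C$.

Let $\gamma$ have size $(D,D)$ and defect $\kappa$ over $k$, and let $y_0$ be transcendental over the field generated by $k$ and the coefficients of $\gamma$. Then
$$\gamma(\cdot,y_0)\text{ has defect}\le\kappa/D\text{ over }k(y_0).\tag{$**$}$$
Indeed, the restrictions to $D$ independent such lines have the same defect and together determine $\gamma$. The same remark applies to the value of a polynomial in one variable at a generic point.

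The next lemma is an elementary form of the algebraicity of formal functions along a curve with ample normal bundle, cf. [Ha].

**4.2.1. Lemma.** *Let $k\subset\mathbb U$ be algebraically closed. Let $\gamma\in\mathbb U[x]^r$ have degree $<D$ and defect $\kappa\le D/4$ over $k$, where $D\ge8$.*

1. *The elements $x,\gamma_1,\dots,\gamma_r$ are algebraically independent over $k$, and $k(x,\gamma)$ is algebraically closed in $\mathbb U(x)$.*
2. *If $\Phi_0,\Phi_1\in k[u]$ are nonzero and coprime, and $e$ is the greater of their degrees, then the rational function $\Phi_0(\gamma)/\Phi_1(\gamma)$ has degree $\ge eD/8$.*

*Proof.* The independence follows from the remark above, since $\kappa<D$.

Let the $k$-derivations $\partial$ of $\mathbb U$ act on $\mathbb U(x)$ with $\partial x=0$. The vectors $\partial\gamma$ form a $\mathbb U$-subspace of codimension $\kappa$ in the space of vectors of degree $<D$. Hence, for each nonzero $a\in k^r$, there are derivations $\partial,\partial'$ and nonzero polynomials $\pi,\pi'$ with
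$$\partial\gamma=\pi a,\quad\deg\pi\le\kappa;\qquad\partial'\gamma=\pi'a,\quad\deg\pi'\ge D-1-\kappa.$$

Let $w\in\mathbb U[x]$ be algebraic over $k(x,\gamma)\cong k(x,u)$. Denote by $w^{(j)}$ its $j$-th derivative with respect to $u$ in the direction $a$. By the chain rule,
$$w^{(j+1)}=\partial w^{(j)}/\pi=\partial'w^{(j)}/\pi'.$$
The first equality shows that $\pi^{2j}w^{(j)}$ is a polynomial. The second shows that
$$\deg w^{(j)}\le\deg w-j(D-1-\kappa),$$
where $\deg$ is the order of the pole at infinity. Since $3\kappa<D-1$, we conclude that $w^{(j)}=0$ for large $j$.

Applying this to the coordinate directions, we see that $w$ is a polynomial in $\gamma$ whose coefficients are killed by all $\partial/\partial u_i$. These coefficients are killed by all derivations $\partial$, and so lie in $k(x)$. Any element of $\mathbb U(x)$ algebraic over $k(x,\gamma)$ becomes integral over $k[x,\gamma]$, hence a polynomial, after multiplication by a nonzero element of this ring. This proves (1).

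For (2), let $\deg\Phi_0=e$ and $w=\Phi_0(\gamma)$. Let $\xi$ be a common root of $\Phi_0(\gamma)$ and $\Phi_1(\gamma)$. The point $\gamma(\xi)$ has transcendence degree $\le r-2$ over $k$. Hence the vectors
$$(\partial\gamma)(\xi)=\partial(\gamma(\xi))-\gamma'(\xi)\,\partial\xi$$
lie in a proper subspace of $\mathbb U^r$. Choose $a$ outside these finitely many subspaces and such that $w^{(e)}$ is a nonzero constant. Then $\pi(\xi)=0$ for each common root $\xi$.

Each derivative lowers the order at $\xi$ by at most $1+\operatorname{ord}_\xi\pi$. Thus $\operatorname{ord}_\xi w\le2e\operatorname{ord}_\xi\pi$, and the greatest common divisor of $\Phi_0(\gamma)$ and $\Phi_1(\gamma)$ has degree $\le2e\kappa$. On the other hand, $\deg w\ge e(D-1-\kappa)$. So the degree of the ratio is at least $e(D-1-3\kappa)\ge eD/8$. ∎

**4.2.2. Proposition.** *Let $\mathcal Z$ be an irreducible variety, projective and dominant over $T_{\mathbb C}$, whose geometric generic fiber has no uniruled component. Let $z\in\mathcal Z(\mathbb U(x,y))$ be generic over $\mathbb C$ and lie over a surface $\gamma$ of size $(D,D)$ and defect $\kappa\le D^2/(1000r^2)$ over $\mathbb C$.*

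*If $D$ is large compared to $r$ and $\dim\mathcal Z$, then $z=\sigma(\gamma)$ for a rational section $\sigma$ of $\mathcal Z\to T$. It is defined over an algebraically closed field $k$ over which $\gamma$ has defect $\le D^2/4$.*

*Proof.* Note that no rational curve in a fiber of $\mathcal Z$ passes through a point generic over $\mathbb C$.

Take $x_1,x_2,\dots,y_1,y_2,\dots\in\mathbb U$ algebraically independent over the coefficients of $z$. Each point $z_{ij}=z(x_i,y_j)$ is generic over $\mathbb C$.

*Step 1.* The curve $z(x_i,\cdot)$ is defined over the algebraic closure of the field generated over $\mathbb C$ by $y_j$, $z_{ij}$, and the coefficients of $\gamma(x_i,\cdot)$.

This is Mori's bend and break argument. If the claim fails, the curve moves in a nonconstant family of lifts of $\gamma(x_i,\cdot)$ taking the value $z_{ij}$ at $y_j$. We obtain a rational map $B\times\mathbb A^1\dashrightarrow\mathcal Z$, with $B$ a smooth complete curve, which contracts $B\times\{y_j\}$. By the rigidity lemma it has a point of indeterminacy on $B\times\{y_j\}$. Resolving it gives a rational curve through $z_{ij}$ in a fiber, which is impossible. The symmetric claim holds for $z(\cdot,y_j)$.

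*Step 2.* For $1\le i,j\le D$, let $k_{ij}$ be the algebraic closure of the field generated over $\mathbb C$ by the following data:

- the point $z_{11}$;
- $x_\nu$ and the coefficients of $\gamma(x_\nu,\cdot)$, for $\nu\le i$;
- $y_\nu$ and the coefficients of $\gamma(\cdot,y_\nu)$, for $\nu\le j$.

By Step 1, the restrictions of $z$ to these $i+j$ lines are defined over $k_{ij}$. Put $t_{ij}=\operatorname{trdeg}_{\mathbb C}k_{ij}-i-j$. Restriction of surfaces to the lines is a linear map of rank $r(iD+jD-ij)$. Hence
$$-\kappa\le t_{ij}-r(iD+jD-ij)\le\dim\mathcal Z.$$

Put $m=\lfloor D/(16r)\rfloor$ and
$$\Delta_{ij}=t_{i+1,j}+t_{i,j+1}-t_{i+1,j+1}-t_{ij}.$$
The sum of the $\Delta_{ij}$ over $1\le i,j\le m$ telescopes. It is at most
$$rm^2+2(\kappa+\dim\mathcal Z)<(r+1)m^2.$$
So $\Delta_{ij}\le r$ for some $i,j\le m$. Let $k=k_{ij}$. The defect of $\gamma$ over $k$ is at most $\kappa+2rmD+\dim\mathcal Z\le D^2/4$.

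The point $z_{i+1,j+1}$ is defined both over $k_{i+1,j}(y_{j+1})$ and over $k_{i,j+1}(x_{i+1})$. By the submodularity of transcendence degree, it has transcendence degree $\le\Delta_{ij}\le r$ over $k(x_{i+1},y_{j+1})$. Its image in $T$ has transcendence degree $r$ by $(**)$. Renaming $(x_{i+1},y_{j+1})$ as $(x,y)$, we find that $z(x,y)$ is algebraic over $k(x,y,\gamma(x,y))$.

*Step 3.* Apply 4.2.1(1) over $\overline{k(y)}$, which is possible by $(**)$. It gives $z=\sigma(\gamma,x)$, where $\sigma\colon T\times\mathbb A^1\dashrightarrow\mathcal Z$ is a rational map over $T$ defined over $\overline{k(y)}$.

The curve $x'\mapsto\sigma(\gamma(x,y),x')$ lies in a fiber and passes through $z(x,y)$. So it is constant, and $\sigma$ does not depend on its second argument. Thus $z$ is defined over $\overline{k(y)}(\gamma)$. By symmetry it is also defined over $\overline{k(x)}(\gamma)$. The components of $\gamma$ are algebraically independent over $k(x,y)$, so these two fields intersect in $k(\gamma)$. ∎

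### 4.3. Minimal families

**4.3.1. Theorem.** *The generic fiber of a minimal soluble family $\mathcal Y$ is rationally connected.*

*Proof.* Let $C$ be the constant of 4.1.1 for $\eta=1/(1000r^2)$. That proposition embeds $\mathbb R(\mathcal Y)$ in a real field $\Omega(x,y)$, so $\mathcal Y_{\mathbb C}$ is irreducible.

Regard the generic fiber of $\mathcal Y_{\mathbb C}$ over the algebraic closure of $\mathbb C(T)$ in $\mathbb C(\mathcal Y)$. Take its maximal rationally connected quotient, and let $\mathcal Z$ be a model of this quotient, projective over $T_{\mathbb C}$. We must show that $\mathbb C(\mathcal Z)=\mathbb C(T)$.

Suppose that there is a function $\varphi\in\mathbb C(\mathcal Z)\smallsetminus\mathbb C(T)$. Write it as a ratio $\varphi_0/\varphi_1$ of complex forms on $\mathcal Y$. There is a constant $C'$ such that, on every pair of size $(D,D)$ and slope $\le C$, both forms take values of degree $\le C'D$ in $x$. Let $L$ be a finite dimensional space of forms whose complexification contains the products of $\varphi_0$ and $\varphi_1$ with all polynomials in $u$ of degree $\le8C'$.

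By 3.3.3 and 4.1.1, there is a pair $\lambda=(\gamma,v)$ of large size $(D,D)$ with $L_\lambda=0$, slope $\le C$, locus $\mathcal Y$, and defect $\le\eta D^2$. By 4.2.2,
$$\varphi(\lambda)=\Phi_0(\gamma)/\Phi_1(\gamma)$$
with coprime $\Phi_0,\Phi_1\in k[u]$. By $(**)$ and 4.2.1(2), these polynomials have degree $\le8C'$.

The form $\Phi_1\varphi_0-\Phi_0\varphi_1\in L\otimes k$ vanishes on $\lambda$. It is nonzero, since $\varphi\notin\mathbb C(T)$. But evaluation at $\lambda$ is injective on $L\otimes\Omega$ and remains so after an extension of scalars. This is a contradiction. ∎

**4.3.2. Corollary.** *For every soluble family $\mathcal X$ there is a family $\mathcal W$ with the following properties.*

1. *Its generic fiber $W$ is smooth and rationally connected, and maps to the generic fiber of $\mathcal X$.*
2. *For every $\gamma\in\mathbb R[[x]][y]^r$ there is a nonzero vector $v$ over $\mathbb R[[x]][y]$ such that $(\gamma,v)$ satisfies the equations of $\mathcal W$.*

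*Proof.* Let $\mathcal Y\subset\mathcal X$ be minimal soluble, with constant $c$. Let $W$ be a projective resolution of its generic fiber, and $\mathcal W$ the closure of $W$ in a projective space over $T$.

The map $\mathcal Y\dashrightarrow\mathcal W$ is given by forms, whose common zeros make up a proper subfamily $\mathcal Y'$. These forms take a lift of slope $\le c$ which does not lie in $\mathcal Y'$ to a lift of slope $\le c'$, for some constant $c'$.

Let $\gamma$ be a real surface. Compose a multiple of the constant test $\gamma$ with a multiple of a test excluding $\mathcal Y'$ up to slope $2c$. A solution of slope $\le c$ in $\mathcal Y$ does not lie in $\mathcal Y'$, so its surface has a lift to $\mathcal W$ of slope $\le c'$. Applying 3.3.1 twice, we get a lift of $\gamma$ to $\mathcal W$ of slope $\le2c'$. By Tarski's principle there is such a lift over $\mathbb R$.

Now let $\gamma\in\mathbb R[[x]][y]^r$ with $\deg_y\gamma<b$. For each $a$, its truncation modulo $x^a$ has a lift with $\deg_yv\le2c'b$. We may assume that $x$ does not divide $v$. The bound on $\deg_yv$ does not depend on $a$, so 2.3.1 applies to the coefficients of $v$ as a polynomial in $y$. ∎

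## 5. Existence of sections

In this section $\delta\in R$ is a nonzero nonunit, and $\mathcal W\subset\mathbb P^p_R$ is a subscheme given by forms $G=(G_i)$. We assume that $\mathcal W$ is smooth over $R[1/\delta]$, with rationally connected fibers. Denote by $\widehat{\mathcal W}\subset\mathbb A^{p+1}_R$ the cone $\{G=0\}$. A vector is *unimodular* if its coordinates generate the unit ideal.

### 5.1. Polynomial arcs

An *arc of degree $e$* is a vector
$$\phi=\phi_0+\phi_1\tau+\dots+\phi_e\tau^e$$
with $G(\phi)=0$. These arcs form a scheme $\mathcal H_e$, which we regard as a scheme over $\widehat{\mathcal W}$ by means of $\phi_0$. Let $\mathfrak h_e$ be the corresponding ideal of 2.3.2.

**5.1.1. Lemma.** *Suppose that $\dim\mathcal W_K>0$. There is an integer $c$ with the following property. Let $V$ be a complete discrete valuation ring over $R$ in which $\delta$ is a nonzero nonunit, and let $w\in\widehat{\mathcal W}(V)$ be unimodular. Then there are at most $c$ arcs $\phi^\nu$ over $V$, of degrees $e_\nu\le c$, such that*

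1. *$\phi^\nu_0=w$ and $\delta^c\in\mathfrak h_{e_\nu}(\phi^\nu)V$;*
2. *$\delta^c\cdot\mathrm{id}=\Phi A+B\,dG(w)$ for some matrices $A,B$ over $V$, where $\Phi$ has columns $\phi_1^\nu$.*

*Proof.* Suppose that each $c$ has a counterexample. Let $(V^*,w)$ be a nonprincipal ultraproduct of them. The ring $V^*$ is a henselian valuation ring, and so is $O=V^*[1/\delta]$. The residue field $\Lambda$ of $O$ carries the nontrivial henselian valuation with ring $V^*/\bigcap_j\delta^jV^*$. Hence $\Lambda$ is large.

Let $\bar w$ be the image of $w$ over $\Lambda$, and take a curve $f$ through $[\bar w]$ as in 2.2.1. Since $H^1(f^*T(-2))=0$, the space of curves with $f(0)=[\bar w]$ is smooth at $f$, and so is the map $f\mapsto f'(0)$. As $\Lambda$ is large, there are finitely many such curves over $\Lambda$, with $f^*T$ ample, whose derivatives span the tangent space.

Write each of these curves as an arc $\phi$ of degree $e=\deg f$ with $\phi_0=\bar w$. Add also a reparametrized arc $(1+\tau)^e\phi(\tau/(1+\tau))$, whose linear coefficient is $\phi_1+e\bar w$. The linear coefficients of all these arcs span $\ker dG(\bar w)$.

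Near each of them, $\mathcal H_e\to\widehat{\mathcal W}$ is a base change of the evaluation map $\operatorname{Hom}(\mathbb P^1,\mathcal W)\to\mathcal W$. So it is smooth there [K1, II.3.5]. By Hensel's lemma the arcs lift to arcs $\phi^\nu$ over $O$ with $\phi_0^\nu=w$.

Substituting $\delta^j\tau$ for $\tau$, we may assume that the arcs are defined over $V^*$. This substitution is invertible over $O$, so $\mathfrak h_{e_\nu}(\phi^\nu)O=O$.

The cone is smooth at the $O$-point $w$. Hence the kernel and the image of $dG(w)$ over $O$ are direct summands, and by Nakayama's lemma the $\phi_1^\nu$ generate the kernel. Therefore $\mathrm{id}=\Phi A+B\,dG(w)$ over $O$.

Clearing denominators gives (1) and (2) over $V^*$ for some $c$. By Łoś's theorem they hold, with this $c$, for almost all the counterexamples. This is a contradiction. ∎

### 5.2. Correction of approximate sections

We now attach rational curves to kill an obstruction in $H^1$, as in [GHS]. The gluing is done by formal patching, cf. [HH].

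**5.2.1. Theorem.** *There is an integer $m$ with the following property. Suppose that a nonzero vector $v\in R^{p+1}$ satisfies $G_i(v)\in\delta^mI^{\deg G_i}$ for all $i$, where $I$ is the ideal generated by the coordinates of $v$. Then $\mathcal W(K)\ne\varnothing$.*

*Proof.* We may assume that $\dim\mathcal W_K>0$. Let $\mathfrak h$ be the ideal of 2.3.2 for $\widehat{\mathcal W}$ over $R$. Take $c$ as in 5.1.1, and so large that $(\delta X_i)^c\in\mathfrak h+(G)$ for each coordinate $X_i$. Then 2.3.2 applies, with this $c$, to every unimodular approximate zero of $G$. Put
$$\mu=2c+1,\qquad m=5c+1.$$

Let $S\to\operatorname{Spec}R$ be a nonempty sequence of blow-ups of closed points such that $\mathcal L=I\mathcal O_S$ is invertible. The coordinates of $v$ generate $\mathcal L$, and $G(v)\equiv0\bmod\delta^m$ in the corresponding powers of $\mathcal L$. Below, all vectors have coordinates in $\mathcal L$. Since $G$ is homogeneous, we may compute in any local trivialization. Put $S_j=\{\delta^j=0\}\subset S$.

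Each exceptional curve $E$ is a projective line over $\mathbb R$ or $\mathbb C$. By a *general point* $P\in E$ we mean a point rational over this field and outside a suitable finite set. Near $P$ we have $E=\{s=0\}$, and $\delta$ is a power of $s$ times a unit. Complete $s$ to a system of parameters $s,t$ at $P$, and let $R_P$ be the completed local ring.

Let $H_P$ be the closure of the local curve $\{t=0\}$. It is integral and finite over the henselian ring $R$, hence local. So it meets $S_1$ only at $P$.

Let $\mathcal P$ be a finite set of general points meeting every exceptional curve, and put $H=\sum_{P\in\mathcal P}H_P$. Then $H$ is ample, and $U=S\smallsetminus H$ is affine. A line bundle on $S$ is determined by its degrees on the exceptional curves. Hence the $H_P$ generate $\operatorname{Pic}S$, and $\mathcal L$ is trivial on $U$.

*Step 1: local arcs.* Let $V$ be the completed local ring at the generic point of an exceptional curve $E$. By 2.3.2, $v$ is congruent modulo $\delta^{m-c}$ to a point of $\widehat{\mathcal W}(V)$. Take arcs $\phi^\nu$ through this point as in 5.1.1. Modulo $\delta^{m-c}$, these arcs and the relations (1) and (2) extend to a neighborhood of every general point $P\in E$.

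Apply 2.3.2 over $R_P$, first to the constant term and then to the other coefficients. We obtain exact arcs $\phi_P^\nu$ over $R_P$ with
$$\phi^\nu_P(0)\equiv v\bmod\delta^{m-c},\qquad\phi_P^\nu\equiv\phi^\nu\bmod\delta^\mu.$$

*Step 2: choice of the points.* Let $\mathcal T$ be the kernel of $dG(v)$ on $\mathcal L^{\oplus(p+1)}|_{S_\mu}$. Near general points, the reductions $\zeta^\nu$ of the $\phi^\nu_1$ are sections of $\mathcal T$. By 5.1.1(2), the subsheaf which they generate contains $\delta^c\mathcal T$.

The real vector space $H^1(\mathcal T)$ is finite dimensional. For any $\mathcal P$ as above, it is the cokernel of the map
$$\mathcal T(U)\longrightarrow\bigoplus_{P\in\mathcal P}\mathcal T_P[1/t]/\mathcal T_P.$$
Choose $\mathcal P$ and one index $\nu(P)$ for each $P\in\mathcal P$ so that the classes of the elements of $\mathcal O_P\,\zeta^{\nu(P)}/t$ span as large a subspace as possible. We claim that this subspace contains $\delta^cH^1(\mathcal T)$.

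Let $\vartheta$ be a linear functional vanishing on it. By maximality, $\vartheta$ kills the classes of $\mathcal O_P\,\zeta^\nu/t$ for all $\nu$ and all general $P\notin\mathcal P$.

Let $\mathfrak m$ be the maximal ideal of $R$. For large $j$, the sheaf $\mathfrak m^j\mathcal T$ has affine support. So $H^1(\mathcal T)=H^1(\mathcal T/\mathfrak m^j\mathcal T)$. The latter sheaf lives on a projective curve over $\mathbb R$ which coincides with $S_\mu$ near general points. By duality on this curve, $\vartheta$ is given by a homomorphism
$$\vartheta\colon\mathcal T/\mathfrak m^j\mathcal T\to\omega.$$
The dualizing sheaf $\omega$ is invertible near general points, and the trace identifies $t^{-1}\omega_P/\omega_P$ with the dual of $\mathcal O_P/t$. Hence $\vartheta(\zeta^\nu)\in t\omega_P$ for all general $P$.

A generically nonzero section of $\omega$ is, at a general point, a nonzero power of $s$ times a generator. Such a section does not lie in $t\omega_P$. Thus all $\vartheta(\zeta^\nu)$ vanish near general points, and so does $\delta^c\vartheta$. Since principal parts at general points span $H^1(\mathcal T)$, the functional $\vartheta$ kills $\delta^cH^1(\mathcal T)$. This proves the claim.

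We now fix $\mathcal P$ and write $\zeta_P=\zeta^{\nu(P)}$.

*Step 3: successive approximation.* Let $R_U$ and $R_P'$ be the $\delta$-adic completions of $\mathcal O(U)$ and $R_P[1/t]$. For each $j\ge4c+1$ we construct an exact zero $w$ of $G$ over $R_U$, exact arcs $\phi_P$ over $R_P$, and elements $\lambda_P\in\delta^\mu R_P$. They will satisfy
$$w\equiv v,\quad\phi_P\equiv\phi^{\nu(P)}\pmod{\delta^\mu},$$
$$w\equiv\phi_P(\lambda_P/t)\pmod{\delta^j}\quad\text{over }R_P'.$$
For $j=4c+1$ these data are given by 2.3.2 and Step 1, with $\lambda_P=0$.

Given the data for $j$, write $w-\phi_P(\lambda_P/t)=\delta^j\eta_P$. Both vectors on the left are zeros of $G$, so $dG(v)\eta_P\equiv0\bmod\delta^\mu$. By Step 2,
$$\delta^c\eta_P\equiv\xi_P+\beta_P\zeta_P/t-\xi\pmod{\delta^\mu}.$$
Here $\beta_P\in R_P$, and $\xi$ and $\xi_P$ are vectors over $R_U$ and $R_P$ which are killed by $dG(v)$ modulo $\delta^\mu$.

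The vectors $w+\delta^{j-c}\xi$ and $\phi_P(0)+\delta^{j-c}\xi_P$ are zeros of $G$ modulo $\delta^{j+c+1}$. By 2.3.2 they are congruent modulo $\delta^{j+1}$ to exact zeros $w'$ and $a_P$. Next, $a_P\equiv\phi_P(0)\bmod\delta^{j-c}$. So 2.3.2 gives an exact arc $\phi'_P\equiv\phi_P\bmod\delta^{j-2c}$ with $\phi_P'(0)=a_P$.

Put $\lambda_P'=\lambda_P+\delta^{j-c}\beta_P$. Both $\lambda_P$ and $\lambda_P'$ are divisible by $\delta^{2c+1}$. Therefore
$$\phi'_P(\lambda'_P/t)\equiv\phi_P(\lambda_P/t)+\delta^{j-c}(\xi_P+\beta_P\zeta_P/t)\equiv w'\pmod{\delta^{j+1}}.$$
The congruences modulo $\delta^\mu$ are preserved, since $j-2c\ge\mu$. This completes the induction.

*Step 4: algebraization.* The data converge, and in the limit $w=\phi_P(\lambda_P/t)$ for all $P\in\mathcal P$. The arcs have degree $\le c$, so $t^cw$ is defined over $R_P$. Thus $w$ gives compatible sections of $\mathcal L(cH)^{\oplus(p+1)}$ on all the schemes $S_j$.

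The ring $R$ is $\delta$-adically complete. By the theorem on formal functions, these sections come from a section on $S$. It is nonzero and satisfies $G=0$, so it defines a point of $\mathcal W(K)$. ∎

## 6. Proof of the Main Theorem

### 6.1. Formal germs

*Proof of Theorem 1.1.* Let $\mathcal X$ be the model of the system, see 3.2. Recall that $u_1,\dots,u_r$ are algebraically independent elements of $R$, so that $\mathbb R(T)\subset K$. By 3.2.1 the model is soluble. Let $\mathcal W$ and $W$ be given by 4.3.2, and let $G_i(u,v)$ generate the ideal of $\mathcal W$.

Choose a nonzero $\delta_0\in\mathbb R[u]$ such that $\mathcal W$ is smooth, with rationally connected fibers, over $\{\delta_0\ne0\}$. After a linear change of $x$ and $y$, the series $\delta_0\in R$ is not divisible by $x$. Put $\delta=y\delta_0$, and let $m$ be the integer of 5.2.1 for $\mathcal W\times_T\operatorname{Spec}R$.

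By Weierstrass division, $u\equiv\gamma\bmod\delta^m$ for some $\gamma\in\mathbb R[[x]][y]^r$. Take $v$ as in 4.3.2(2), and let $I$ be the ideal of its coordinates. Then
$$G_i(u,v)=G_i(u,v)-G_i(\gamma,v)\in\delta^mI^{\deg G_i}.$$
By 5.2.1, $W$ has a point over $K$, hence over $F$.

Consider the linear map
$$(X_{\alpha,i})\mapsto\sum X_{\alpha,i}\,t^\alpha e_i\in F^N.$$
It does not vanish identically on the image of $W$ in $\mathbb P^p$. Indeed, the linear span of this image is defined over $\mathbb R(u)$, and the elements $t^\alpha e_i$ are linearly independent over $\mathbb R(u)$.

We thus have a rational map from the smooth variety $W_F$ to the projective variety $\{f_j=0\}$. By the Lang–Nishimura lemma, the latter has an $F$-point. ∎

### 6.2. Henselian germs

*Proof of Corollary 1.2.* Let $A$ be the given ring. Its completion $\hat A$ is a domain, finite over a subring isomorphic to $R$. Let $K_A\subset\hat K_A$ be their fields of fractions.

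By Artin approximation [Po], $K_A$ is existentially closed in $\hat K_A$. In particular, $F\otimes_{K_A}\hat K_A$ is a domain. Its field of fractions has transcendence degree $n$ over $K$ and is nonreal if $F$ is. By 1.1, after clearing denominators, the forms have a nontrivial zero over $F\otimes_{K_A}\hat K_A$.

Expand this zero in a basis of $F$ over $K_A$. We get a nontrivial $\hat K_A$-solution of a finite system of forms over $K_A$. This system then has a nontrivial solution over $K_A$, which gives the required zero over $F$. ∎

*Remark.* The bound in 1.1 is sharp for every $F$ finitely generated over $K$. Such a field has a valuation with value group isomorphic to $\mathbb Z^{n+2}$. A diagonal form of degree $d$ whose $d^{n+2}$ coefficients have pairwise distinct values modulo $d$ has no nontrivial zero. We do not know whether the theorem extends to three or more formal variables: the proof of 5.2.1 uses the fact that the exceptional divisors are curves.
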